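\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathrm N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
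\newcommand{\cZ}{\mathcal Z}
\newcommand{\tY}{\widetilde{\mathcal Y}}
\newcommand{\hZ}{\widehat{\mathcal Z}}
\newcommand{\hw}{\widehat\omega}
\newcommand{\hc}{\widehat c}
\newcommand{\hdeg}{\widehat{\deg}\,}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Arithmetic Siegel--Weil formula on Hilbert modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the arithmetic Siegel--Weil formula of Du and Yang from $\Q$ to every totally real field $F$, and to arbitrary Schwartz functions. The special cycles are CM cycles of codimension $d=[F:\Q]$ on a Hilbert modular variety. The generating series of their heights, including its constant term, is the derivative of a Hilbert Eisenstein series of weight $3/2$. For $d\ge3$ we deduce that the arithmetic theta function is modular modulo numerical equivalence. For $F\neq\Q$ the cycles must be given vertical components: the series formed with Zariski closures is not modular.
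\end{abstract}

\maketitle

\section{Introduction}

The degrees of Heegner divisors are Fourier coefficients of an Eisenstein series of weight $3/2$, and their Faltings heights appear when this series is differentiated in $s$. Kudla, Rapoport and Yang \cite{KRY} found this second term identity, the arithmetic Siegel--Weil formula, on Shimura curves. On $X_0(1)$ it is due to Kudla and Yang \cite{Ya}, and Bruinier and Funke \cite{BF} reproved it by theta lifting. Du and Yang \cite{DY} proved it on $X_0(N)$ for square free $N$, together with the modularity of the arithmetic theta function. Zhu \cite{Zh} treated the scalar valued series for all $N$, and Du \cite{Du} has recently obtained a doubling identity at every level.

In these works the special cycles are divisors on a curve. The same is true in Yuan's work on Shimura curves over totally real fields \cite{Yu}. In codimension two, Howard \cite{Ho} studied CM cycles on quaternionic Shimura surfaces and computed their intersection with an embedded Shimura curve.

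In this paper we keep the split ternary quadratic space of \cite{DY} and replace $\Q$ by a totally real field $F$ of any degree $d$. The space is then indefinite at \emph{every} real place, and the special cycles have codimension $d$. For $d>1$ there is no Delta function, the cycles are not divisors of Borcherds products, and their Zariski closures have the wrong heights.

We now describe the results. Let $\OO$, $d_F$ and $\A$ be the integers, the discriminant and the adeles of $F$. Put $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ and
$$
\xi(s)=d_F^{s/2}\Gamma_\R(s)^d\zeta_F(s),\qquad C=\tfrac12(\log4\pi+\gamma).
$$
The group $G=\PGL_2$ over $F$ acts by conjugation on
$$
V=\left\{x=\begin{pmatrix}a&b\\c&-a\end{pmatrix}\in M_2(F)\right\},\qquad Q(x)=\det x .
$$
Let $K=\PGL_2(\widehat\OO)$, and fix \emph{any} real valued $K$-invariant Schwartz function $\varphi$ on $V(\A_f)$. With $\ell=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $\vol(\widehat\OO^\times)=1$, set
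$$
P(s)=\frac{d_F^{(s-1)/2}}{\zeta_F(1-s)}\int_{\A_f^\times}\varphi(b\ell)|b|^{1-s}d^\times b .
$$
This is a finite sum of exponentials, and $P(1)=\varphi(0)$.

Let $\cY=\coprod_\fc\cY_\fc$ be the Hilbert modular stack over $\Z$, where $\fc$ runs over the $h^+$ narrow ideal classes. Let $Y=\cY(\C)$, and let $\mathcal X$ be the minimal compactification. Points and integrals are counted in the orbifold sense. On $\HH^d$ put
$$
\mu_j=\frac{dx_j\,dy_j}{2\pi y_j^2},\qquad\mu=\mu_1\cdots\mu_d,\qquad\text{so that}\quad\vol(Y):=\int_Y\mu=h^+|\zeta_F(-1)|.
$$
Let $\overline\Omega$ be the rank $d$ Hodge bundle. We metrize it by a polarization, scaled so that $\hw=\det\overline\Omega$ has the metric
\begin{equation}\label{eq:metric}
\|\alpha\|^2=(2\pi e^C)^{-d}\Big|\int_{A(\C)}\alpha\wedge\bar\alpha\Big|.
\end{equation}

For totally positive $n\in F$, the vectors of norm $n$, weighted by $\varphi$, define a $0$-cycle $Z(n)$ on $Y$. It is obtained by a unique Hecke operator from the cycle of points with CM by the maximal order of $F(\sqrt{-n})$. We define the $1$-cycle $\cZ(n)$ on $\cY$ by applying the same operator integrally (Section \ref{sect:model}). For other $n$ put $\cZ(n)=0$. Let $\Xi(n,v)$, $v\in\R_{>0}^d$, be Kudla's Green current (Section \ref{sect:Green}). We set $\hZ(n,v)=(\cZ(n),\Xi(n,v))$ for $n\ne0$, and
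\begin{equation}\label{eq:Z0}
\hZ(0,v)=(-2)^d\varphi(0)\,\hc_d(\overline\Omega)+\Big(0,\ \Xi(0,v)-\sum_{i}\big(\varphi(0)\log v_i+\tfrac2dP'(1)\big)\prod_{j\ne i}(-\mu_j)\Big).
\end{equation}
For $d=1$ one also adds, as in \cite{DY}, the multiple of the cusp dictated by the growth of $\Xi(n,v)$. The arithmetic theta function is
$$
\widehat\phi(\tau)=\sum_{n\in F}\hZ(n,v)q^n,\qquad\tau\in\HH^d,\quad v=\Im\tau,\quad q^n=e^{2\pi i\tr(n\tau)} .
$$
Our first result says that it is modular modulo numerical equivalence on $\mathcal X$.

\begin{theorem}\label{theo:modularity}
Assume $d\ge3$. Let $\widehat{\mathcal L}$ be any line bundle on $\mathcal X$, with a smooth metric of moderate growth on $Y$. Then $\langle\widehat\phi(\tau),\widehat{\mathcal L}\rangle$ is a real analytic Hilbert modular form of parallel weight $3/2$.
\end{theorem}

This rests on an intersection formula valid for all $d$. Let $\widetilde\varphi\in S(V(\A))$ be the product of $\varphi$ with the Kudla--Millson function $(2\pi(b-c)^2-1)e^{-\pi(2a^2+b^2+c^2)}$ at each real place. Let $r$ be the Weil representation, and let $g_\tau$ be the usual element of the metaplectic group taking $i$ to $\tau$. With $d^\times b=db/|b|$ at the real places, the function
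$$
f_s(g')=\frac1{\xi(s)}\int_{\A^\times}\big(r(g')\widetilde\varphi\big)(b\ell)\,|b|^{1-s}d^\times b
$$
is a section of the principal series, and $f_1(g')=r(g')\widetilde\varphi(0)$ is the Siegel--Weil section. Write $\N v=v_1\cdots v_d$, and let $B'$ be the Borel subgroup of $\SL_2$. Our normalized Eisenstein series of weight $3/2$ is
$$
\cE(\tau,s)=\frac{\vol(Y)}2\,\frac{\xi(2s)}{\xi(2)}\,(\N v)^{-3/4}\sum_{\delta\in B'(F)\backslash\SL_2(F)}f_s(\delta g_\tau).
$$
The main result of the paper is the following.

\begin{theorem}[Arithmetic Siegel--Weil formula]\label{maintheo}
For every totally real field $F$ and every $\varphi$ as above,
$$
\tfrac12\deg\widehat\phi(\tau)=\cE(\tau,1),\qquad\langle\widehat\phi(\tau),\hw\rangle=\cE'(\tau,1).
$$
\end{theorem}

No prime is inverted and no Fourier coefficient is omitted. Higher level enters through $\varphi$. Indeed, the Hodge bundle is pulled back from level one, so heights depend only on direct images, and taking the direct image sums the Schwartz function over $K$. For $F=\Q$ and the lattice of \cite{DY} one recovers in this way their degree and height formulas, including the correction terms at $p\mid N$ (Remark \ref{rem:DY}).

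The proof has three ingredients. The first follows the method of \cite{BF} and \cite{DY}. Let $\cG(z,s)$ be the weight $0$ Eisenstein series on $Y$, normalized as in \eqref{eq:G}, and let $I(\tau,\cdot)$ be the Kudla--Millson lifting.

\begin{theorem}[Theta lifting]\label{theo:lift}
One has $I(\tau,\cG(\cdot,s))=2\cE(\tau,s)$.
\end{theorem}

For $d=1$, the Kronecker limit formula says that $\frac12\cG'(z,1)=-\frac1{12}\log\|\Delta(z)\|$. For $d>1$, $\cG'(z,1)$ is essentially Asai's function \cite{As}. The second ingredient shows that it still computes the heights $h$ of special cycles with respect to $\hw$. For maximal orders this is a restatement of the averaged Colmez formula of \cite{AGHM} and \cite{YZ}, which is the deepest input we use.

\begin{theorem}[Kronecker limit formula on CM cycles]\label{theo:CM}
For $n\gg0$ one has $h(\cZ(n))=\frac12\cG'(Z(n),1)$.
\end{theorem}

The third ingredient is needed for the constant term.

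\begin{theorem}\label{theo:constant}
For $d\ge2$, on each component $\cY_\fc$,
$$
\langle\hc_d(\overline\Omega),\hw\rangle=\Big(\frac{\xi'(2)}{\xi(2)}+\frac d2\Big)\int_{Y_\fc}c_d(\overline\Omega).
$$
\end{theorem}

Formulas of this kind are predicted in \cite{MR1}. For $d=1$ this is the formula of Bost and K\"uhn \cite{Kuhn}, and for $d=2$ it should be compared with the formula for $\hw^3$ in \cite{BBK}. We prove it by computing the self-intersection of the zero section of the universal abelian scheme, starting from a theorem of Maillot and R\"ossler \cite{MR2}.

The paper has two parts. Part 1 contains the proof of Theorem \ref{theo:lift} and the CM values of $\cG$. In Part 2 we prove Theorem \ref{theo:CM} in Section \ref{sect:model}, study the Green currents in Section \ref{sect:Green}, and prove Theorems \ref{theo:constant}, \ref{maintheo} and \ref{theo:modularity} in Sections \ref{sect:constant}, \ref{sect:proof} and \ref{sect:modularity}. In the last section we also show that Zariski closures give a non-modular series for every $F\ne\Q$.

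Two natural statements are not proved here. One is modularity in the arithmetic Chow group itself for $d\ge2$; on the generic fiber, compare \cite{Ku2}, where modularity in such situations is derived from the Beilinson--Bloch conjecture. For $d=2$ we do not prove numerical modularity either, because of the Hirzebruch--Zagier divisors. The other is that $\cZ(n)$ agrees with the virtual class of the moduli space of special endomorphisms.

\part{Theta lifting and CM values}

\section{Basic set-up and theta lifting}\label{sect:lift}

Each $Y_\fc$ is a quotient $\SL(\fa\oplus\fb)\backslash\HH^d$, and $z$ corresponds to $A_z=\C^d/(\fa z+\fb)$. Put $[G]=G(F)\backslash G(\A)$. There is a finite covering of constant degree
$$
Y\longrightarrow G(F)\backslash(\C-\R)^d\times G(\A_f)/K=[G]/\mathrm{PSO}(2)^dK .
$$
So a function $f$ on the right side is a function on $Y$, and $\int_Yf\mu$ is $\vol(Y)$ times its mean on $[G]$.

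Let $B$ be the Borel subgroup of $G$, with elements $n(x)m(y)=\left(\begin{smallmatrix}y&x\\0&1\end{smallmatrix}\right)$, and let $\mathbf K=\mathrm{PO}(2)^dK$. Put $H(n(x)m(y)k)=|y|$ and
\begin{equation}\label{eq:G}
\cG(g,s)=\frac{2\xi(2s)}{\xi(s)}\sum_{\delta\in B(F)\backslash G(F)}H(\delta g)^s .
\end{equation}
The sum has constant term $H^s+\frac{\xi(2s-1)}{\xi(2s)}H^{1-s}$. Hence $\cG(g,s)=\cG(g,1-s)$, and $\cG$ is holomorphic at $s=1$ with value $1$. The partial Laplacians $\Delta_j=y_j^2(\partial_{x_j}^2+\partial_{y_j}^2)$ act on $\cG$ by $s(s-1)$, so
\begin{equation}\label{eq:Laplace}
\Delta_j\cG'(z,1)=1 .
\end{equation}
We use the measure $dg=dx\,|y|^{-1}d^\times y\,dk$ with $\vol(F\backslash\A)=\vol(\mathbf K)=1$. The residue at $s=1$ gives $\vol([G])=2\xi(2)$. By reduction theory, $[G]$ is covered by a Siegel set of elements $m(y)\kappa$, with $y\ge1$ real and $\kappa$ in a compact set. There $H\asymp y^d$. Growth conditions at the cusps refer to this set.

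For $x\in V$ and $z_j=x_j+iy_j$, put
\begin{equation}\label{eq:u}
p_j=\frac{c_j|z_j|^2-2a_jx_j-b_j}{y_j},\qquad u_j=\pi v_j\frac{|c_jz_j^2-2a_jz_j-b_j|^2}{y_j^2}=\pi v_j\big(p_j^2-4Q(x)_j\big).
\end{equation}
For $J\subset\{1,\dots,d\}$, define a $\mathbf K$-invariant function on $[G]$ by
$$
\theta_J(n,v)(z,g)=\sum_{Q(x)=n}\varphi(g^{-1}x)\,e^{-(u_1+\dots+u_d)}\prod_{j\notin J}(2\pi v_jp_j^2-1).
$$
We write $\theta=\theta_\emptyset$ and $\theta_i=\theta_{\{i\}}$. A star means that $x=0$ is omitted. Termwise differentiation gives
\begin{equation}\label{eq:lower}
v_j\frac{\partial}{\partial v_j}\theta_J(n,v)=-\frac12\Delta_j\theta_{J\cup\{j\}}(n,v)\qquad(j\notin J).
\end{equation}
The Kudla--Millson kernel \cite{KM} and the theta lifting are
$$
\Theta(\tau)=\sum_n\theta(n,v)q^n,\qquad I(\tau,f)=\int_Yf\,\Theta(\tau)\,\mu .
$$
At $g\in G(\A)$ one has $\Theta(\tau)=(\N v)^{-3/4}\sum_x(r(g_\tau)\widetilde\varphi)(g^{-1}x)$. So $\Theta$ is modular of parallel weight $3/2$. By the next lemma, so is $I(\tau,f)$ for every $f$ of moderate growth.

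\begin{lemma}\label{lem:decay}
Let $J\ne\{1,\dots,d\}$, and let the $v_j$ be bounded below by a positive constant.
\begin{enumerate}
\item For every $M$ there is $M'$ with $\theta_J(n,v)=O(|v|^{M'}e^{2\pi\tr(nv)}H^{-M})$. The same holds for its invariant derivatives.
\item If $-n$ is not a square and $v$ is fixed, the sum defining $\theta_J(n,tv)$ is absolutely $O(e^{-\epsilon tH^{2/d}})$ for some $\epsilon>0$, for all $t\ge1$ and all large $H$.
\item $\int_Y|\theta_J^*(0,v)|\mu=O((\N v)^{-1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi$ be the standard character of $F\backslash\A$. For $\Psi\in S(V(\A))$ put
$$
\widehat\Psi(a;c,m)=\int_\A\Psi(a,b,c)\psi(bm)\,db .
$$
We have $\sum_n\theta_J(n,v)q^n=\sum_x\Psi_\tau(g^{-1}x)$ for a $\mathbf K$-invariant Schwartz function $\Psi_\tau$. Its seminorms grow polynomially in $v$ when $\Re\tau$ is bounded. Since
\begin{equation}\label{eq:vanish}
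\int_\R(2\pi vb^2-1)e^{-\pi vb^2}db=0,
\end{equation}
one has $\widehat\Psi_\tau(a;0,0)=0$ for all $a$. This property is preserved by $B(\A)$, so it holds for all $G(\A)$-translates of $\Psi_\tau$. At $g=m(y)\kappa$, Poisson summation in $b$ therefore turns the sum into
$$
y^d\sum_a\sum_{(c,m)\ne0}\widehat{\kappa\Psi_\tau}(a;yc,ym).
$$
This decreases rapidly in $y$. Taking Fourier coefficients in $\Re\tau$ gives (1).

If $-n$ is not a square, every $x$ of norm $n$ has $c\ne0$. So the majorant $\sum_j(p_j^2-2n_j)$ is $\gg y^2$ on all terms, and (2) follows.

For (3), group the vectors by isotropic lines. Then $\theta_J^*(0,v)(g)=\sum_{B(F)\backslash G(F)}U(\delta g)$, where
$$
U(n(x)m(y)k)=\sum_{b\in F^\times}\Psi_0(b\sqrt v/y)
$$
and $\Psi_0\in S(\A)$ has integral zero by \eqref{eq:vanish}. As a function of the idele $\sqrt v/y$, this sum decreases rapidly at large norm, and it is bounded by Poisson summation. Its absolute integral against $|y|^{-1}d^\times y$ is thus a constant times $(\N v)^{-1/2}$.
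\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:lift}]
The metaplectic group acts on $\widehat\Psi$ by a Weil representation in $a$ and linearly in $(c,m)$. The terms with $(c,m)=0$ vanish, as above. The remaining $(c,m)$ form one orbit of $\SL_2(F)$. Hence
$$
(\N v)^{3/4}\Theta(\tau)(g)=\sum_{\delta\in B'(F)\backslash\SL_2(F)}\ \sum_{m\in F^\times}\sum_{a\in F}\widehat{g\Psi_\delta}(a;0,m),\qquad\Psi_\delta=r(\delta g_\tau)\widetilde\varphi .
$$
At $g=n(x)m(y)k$ the summand is $|y|\,\psi(-2axm)\widehat\Psi_\delta(a;0,ym)$. For large $\Re s$, integrate against $H^s$ over $B(F)\backslash G(\A)$. The integral over $x$ leaves only $a=0$. The term of $\delta$ becomes
$$
\int_{\A^\times}\widehat\Psi_\delta(0;0,y)|y|^sd^\times y=\xi(s)f_s(\delta g_\tau),
$$
by Tate's functional equation. Multiplying by $\frac{\vol(Y)}{2\xi(2)}\cdot\frac{2\xi(2s)}{\xi(s)}$ gives the theorem for large $\Re s$. It holds for all $s$ by continuation.
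\end{proof}

Write $\cE'(\tau,1)=\sum_nc_n(v)q^n$. By Theorem \ref{theo:lift},
\begin{equation}\label{eq:cn}
c_n(v)=\frac12\int_Y\cG'(z,1)\,\theta(n,v)\,\mu .
\end{equation}

\begin{corollary}\label{cor:c0}
As $\N v\to\infty$ one has $c_0(v)=\kappa(v)+o(1)$, where
$$
\kappa(v)=(-1)^d\vol(Y)\Big[\varphi(0)\Big(\frac{\xi'(2)}{\xi(2)}+\frac d2+\frac14\log\N v\Big)+\frac12P'(1)\Big].
$$
\end{corollary}

\begin{proof}
One has $\int_\R(2\pi b^2-1)e^{-\pi b^2}|b|^{1-s}d^\times b=-s\Gamma_\R(1-s)$, so $f_s(1)=(-s)^dP(s)$. The constant term of $\cE(\tau,s)$ is therefore
$$
\frac{\vol(Y)}2\frac{\xi(2s)}{\xi(2)}(-s)^dP(s)(\N v)^{(s-1)/2}+M(s)(\N v)^{-s/2},
$$
where $M(s)$ comes from the intertwining operator. The total and the first summand are holomorphic at $s=1$, hence so is $M$. Now differentiate.
\end{proof}

\section{CM values of the Eisenstein series}

For $n\gg0$, let $Z(n)=\sum_{Q(x)=n}\varphi(g^{-1}x)[z_x]$ on the component indexed by $g\in G(\A_f)$, where $z_x\in\HH^d$ is the fixed point of $x$. For other $n\ne0$ put $Z(n)=0$. Functions are evaluated on $0$-cycles by linearity.

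For a CM extension $E/F$, let $\CM(E,\ff)$ be the reduced cycle of points with $\End_\OO(A)\cong\OO+\ff\OO_E$. It is defined over $\Q$. The cycle $\CM(E)=\CM(E,\OO)$ is the inverse image of the set of points
\begin{equation}\label{eq:orbit}
[z_\Sigma,tg_E],\qquad t\in E^\times\backslash\A_{E,f}^\times .
\end{equation}
Here $g_E$ is fixed, and the $z_\Sigma$ are the $2^d$ fixed points of $E^\times$ in $(\C-\R)^d$, indexed by the CM types $\Sigma$.

Let $h(A)$ be the stable Faltings height for the metric \eqref{eq:metric}. On $\CM(E)$ it depends only on $\Sigma$ \cite{Co}. Let $\eta$ be the character of $E/F$. In our normalization, the averaged Colmez formula (\cite[Theorem 1.1]{YZ}, \cite{AGHM}) reads
\begin{equation}\label{eq:Colmez}
\frac1{2^d}\sum_\Sigma h(\Sigma)=-\frac12\frac{L'(0,\eta)}{L(0,\eta)}-\frac14\log(d_{E/F}d_F)+\frac{dC}2 .
\end{equation}

\begin{proposition}\label{prop:maximal}
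One has $h(\CM(E))=\frac12\cG'(\CM(E),1)$.
\end{proposition}

\begin{proof}
We use Hecke's formula. The function $\xi(s)\cG(g,s)$ is a Mellin transform of a theta series on $F^2\cong E$. So its mean over \eqref{eq:orbit} is a Tate integral for $E$, which equals the completed zeta function of $E$ times a factor $c_1c_2^s$. The functional equations force $c_2=1$. Since $\cG(\cdot,1)=1$, the mean of $\cG(\cdot,s)$ is $L^*(s)/L^*(1)$, where
$$
L^*(s)=(d_{E/F}d_F)^{s/2}\Gamma_\R(s+1)^dL(s,\eta)=L^*(1-s).
$$
As $\Gamma_\R'(1)/\Gamma_\R(1)=-C$, its derivative at $s=1$ is twice the right side of \eqref{eq:Colmez}.
\end{proof}

For an ideal $\fm\subset\OO$, let $T_\fm(A)=\sum_DA/D$, where $D$ runs over the submodules of $A$ isomorphic to $\OO/\fm$. Here we fix an identification of the polarization module of $A/D$ with the chosen representative of its class. The operator $T_\fm$ acts on $H^s$, and hence on $\cG(\cdot,s)$, by
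$$
\lambda_\fm(s)=\sum_D\Big(\frac{|D\cap D_0|^2}{\N\fm}\Big)^s,
$$
where $D_0$ is any one of the $D$. Since $\lambda_\fm(s)=\lambda_\fm(1-s)$, we get
\begin{equation}\label{eq:lambda}
\lambda_\fm(1)=\deg T_\fm,\qquad\tfrac12\lambda_\fm'(1)=\sum_D\big(\tfrac12\log\N\fm-\log|D\cap D_0|\big).
\end{equation}

\begin{lemma}\label{lem:Hecke}
Let $n\gg0$ and $E=F(\sqrt{-n})$. There are unique numbers $b_\fm(n)$, almost all zero, such that $Z(n)=\sum_\fm b_\fm(n)\,T_\fm\CM(E)$.
\end{lemma}

\begin{proof}
An $\OO$-lattice in $E$ is locally principal over its order. So the $K$-orbit of $g^{-1}x$ depends only on $n$ and on the conductor of the corresponding point, and $Z(n)$ is a finite combination of the $\CM(E,\ff)$.

In the tree of $G(F_\fp)$, the exponent of the conductor of a vertex is its distance from the convex set of $\OO_E$-stable vertices. The multiplicity of a point in $T_\fm\CM(E)$ is the number of stable vertices at distance $\fm$ from it. This number depends only on the conductor $\ff$. It vanishes unless $\ff\mid\fm$, and it is $1$ if $\ff=\fm$. So the $T_\fm\CM(E)$ are related to the $\CM(E,\ff)$ by a unipotent triangular matrix.
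\end{proof}

\part{Arithmetic intersection on Hilbert modular varieties}

\section{Integral models and special cycles}\label{sect:model}

We use the following facts.
\begin{enumerate}
\item[(a)] The stack $\cY_\fc$ is normal and flat over $\Z$, with geometrically irreducible fibers \cite{DP}.
\item[(b)] The compactification $\mathcal X$ is normal and projective, and a power of $\omega$ extends to an ample bundle on it. The cusps are disjoint sections, along which $\omega$ is generated by the canonical differential $\alpha$ of a split torus \cite{Ch,Di}. By ampleness, for some even $k>0$ there is a section $f$ of $\omega^k$ over $\Z$ with constant term $1$ at every cusp. Then $\Div f\subset\cY$ is proper over $\Z$.
\item[(c)] Let $F'$ be the Galois closure of $F$. The splitting model $\tY\to\cY\otimes\OO_{F'}$ is projective, and it is an isomorphism over the generic fiber and the ordinary locus. It is smooth over $\OO_{F'}$, and the ordinary locus is dense in its fibers. On $\tY$, the bundle $\Omega$ has a flag whose quotients $\omega_1,\dots,\omega_d$ are line bundles on which $\OO$ acts by the $d$ embeddings \cite{PR,RX}.
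\end{enumerate}
Cycles and heights over larger rings of integers are pushed down to $\Z$ and divided by the degree of the field.

We follow the conventions of \cite{GS}. Thus $dd^c=\frac i{2\pi}\partial\bar\partial$, $a(\sigma)=(0,\sigma)$, and $\hdeg a(\sigma)=\frac12\int\sigma$. One has $c_1(\overline\omega_j)=\mu_j/2$. For $d\ge2$, the pairings are given by the usual formulas
\begin{align}
\langle(\cZ,\Xi),\hw\rangle&=h(\cZ)+\frac12\int_Y\Xi\wedge c_1(\hw),\label{eq:pair1}\\
k\,\langle\hc_d(\overline\Omega),\hw\rangle&=\hdeg\big(\hc_d(\overline\Omega)\,|\,\Div f\big)-\int_Y\log\|f\|\,c_d(\overline\Omega).\label{eq:pair2}
\end{align}
Here $\cZ$ is a $1$-cycle with proper support. Only proper subvarieties of $\cY$ occur, so no toroidal compactification is needed. Section \ref{sect:constant} will show that \eqref{eq:pair2} does not depend on $f$. For a class $\hZ$ with curvature $\sigma$, we put $\deg\hZ=\int_Y\sigma$ and $\langle\hZ,a(u)\rangle=\frac12\int_Yu\,\sigma$. For $d=1$ we use K\"uhn's pairing \cite{Kuhn}, as in \cite{DY}.

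Let $\cT_\fm$ be the normalization of $\tY\times\tY$ in the correspondence $T_\fm$. The projections $\pi_1,\pi_2:\cT_\fm\to\tY$ are proper, because good reduction is invariant under isogeny. They need not be finite. A CM point extends to a map $\mathcal P:\operatorname{Spec}\OO_L\to\tY$ for some number field $L$. Since $\tY$ is regular, $\mathcal P$ has a refined Gysin map $\mathcal P^!$ \cite[6.6, 20.1]{Fu}. We define
$$
\cT_\fm\mathcal P=\pi_{2*}\mathcal P^![\cT_\fm],\qquad\cZ(n)=\sum_\fm b_\fm(n)\,\cT_\fm\CM(E).
$$
Thus $\cZ(n)$ is the Zariski closure of $Z(n)$ plus a vertical cycle with proper support. The latter is well defined up to rational equivalence in proper vertical subvarieties. For $F=\Q$ the map $\pi_1$ is finite, and there is no vertical part.

For $F=\Q$ the next result is a familiar property of Hecke orbits; see \cite{Au}.

\begin{proposition}\label{prop:Hecke}
One has $h(\cT_\fm\mathcal P)=\lambda_\fm(1)h(\mathcal P)+\frac12\lambda_\fm'(1)$.
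\end{proposition}

\begin{proof}
The isogeny $A\to A/D$ extends over the normal stack $\cT_\fm$. It gives a map $\pi_2^*\omega\to\pi_1^*\omega$ with a vertical divisor $\mathcal V$ and with squared norm $\N\fm$. So
$$
\pi_2^*\hw=\pi_1^*\hw+a(\log\N\fm)-(\mathcal V,0).
$$
On $\mathcal P^![\cT_\fm]$ the first two terms contribute $\deg T_\fm\cdot(h(\mathcal P)+\frac12\log\N\fm)$. Gysin maps commute with intersection by Cartier divisors and with proper push-forward. So $\mathcal V$ contributes the intersection number of $\mathcal P$ with the vertical divisor $\pi_{1*}\mathcal V$.

The multiplicities of $\pi_{1*}\mathcal V$ are computed at generic points of fibers of $\tY$. These points are ordinary, and $\pi_1$ is finite over their local rings. Over such a local ring, of residue characteristic $p$, the multiplicative part of the Tate module is a rank one summand over $\OO\otimes\Z_p$. Choose $D_0$ whose $p$-part is multiplicative. The determinant of $A\to A/D$ on differentials is a unit times the order of the multiplicative part of the $p$-part of $D$. So it has the same valuation as $|D\cap D_0|$. Hence $\pi_{1*}\mathcal V$ is the divisor of the integer $\prod_D|D\cap D_0|$. Now apply \eqref{eq:lambda}.
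\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:CM}]
Differentiating $T_\fm\cG=\lambda_\fm\cG$ at $s=1$ shows that $\frac12\cG'(\cdot,1)$ satisfies the same relation as $h$ in Proposition \ref{prop:Hecke}. The theorem now follows from Proposition \ref{prop:maximal} and Lemma \ref{lem:Hecke}.
\end{proof}

\section{Kudla's Green currents}\label{sect:Green}

We recall a construction of Bismut, Gillet and Soul\'e \cite{BGS}, in the form used by Garcia and Sankaran \cite{GaS}. For $d=1$ it gives Kudla's Green function \cite{Ku1}. Let $w=(w_j)$ be a holomorphic section of a sum $W_1\oplus\dots\oplus W_d$ of hermitian line bundles, and put $u_j=\pi\|w_j\|^2$. For $t>0$ define smooth forms
$$
\phi_{j,t}=e^{-tu_j}\Big(c_1(W_j)+t\,\frac i{2\pi}\frac{\partial u_j\wedge\bar\partial u_j}{u_j}\Big),\qquad\Phi_t=\prod_j\phi_{j,t},\qquad\nu_t=\sum_ie^{-tu_i}\prod_{j\ne i}\phi_{j,t}.
$$
Let $\beta(u)=\int_1^\infty e^{-tu}\frac{dt}t=-\log u-\gamma+O(u)$. If $w_j$ is not identically zero, then $\phi_{j,t}=dd^c\beta(tu_j)+\delta_{w_j=0}$. Differentiating gives $t\partial_t\Phi_t=-dd^c\nu_t$.

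Assume that $w$ is transversal to the zero section. The substitution $w\mapsto w/\sqrt t$ shows that $\Phi_t\to\delta_{w=0}$ as $t\to\infty$, and that $\nu_t=O(1/t)$ in $L^1_{\rm loc}$. Therefore
\begin{equation}\label{eq:Xi}
\Xi_t=\int_t^\infty\nu_{t'}\frac{dt'}{t'}\qquad\text{satisfies}\qquad dd^c\Xi_t+\delta_{w=0}=\Phi_t .
\end{equation}

For $0\ne x\in V$, apply this to $w_j=c_jz_j^2-2a_jz_j-b_j$, with $u_j$ as in \eqref{eq:u}. Then $\phi_{j,1}=(2\pi v_jp_j^2-1)e^{-u_j}\mu_j$. Summing $\varphi(g^{-1}x)\,\Xi_1$ over the nonzero $x$ of norm $n$, we obtain
$$
\Xi(n,v)=\sum_i\Big(\int_1^\infty\theta_i^*(n,tv)\frac{dt}t\Big)\prod_{j\ne i}\mu_j .
$$
By \eqref{eq:Xi} and \eqref{eq:Z0}, the curvature of $\hZ(n,v)$ is $\theta(n,v)\mu$ for every $n$.

\begin{proposition}\label{prop:Green}
Let $d\ge2$. Then $\Xi(n,v)\wedge c_1(\hw)$ is integrable, and
$$
c_n(v)-\frac12\int_Y\Xi(n,v)\wedge c_1(\hw)=\begin{cases}\frac12\cG'(Z(n),1)&\text{if }n\ne0,\\ \kappa(v)&\text{if }n=0.\end{cases}
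$$
\end{proposition}

\begin{proof}
Since $d\ge2$, Lemma \ref{lem:decay} applies to each $\theta_i$, so we may integrate by parts in \eqref{eq:cn}. By \eqref{eq:lower} and \eqref{eq:Laplace},
\begin{equation}\label{eq:flow}
c_n(v)=c_n(Tv)+\frac14\sum_i\int_1^T\!\!\int_Y\theta_i(n,tv)\,\mu\,\frac{dt}t .
\end{equation}
Each $\theta_i^*(n,tv)$ is absolutely integrable for $\mu\,dt/t$ on $Y\times[1,\infty)$. If $-n$ is a nonzero square, this is Lemma \ref{lem:decay}(1), since $\tr(nv)<0$. If $-n$ is not a square, it follows from (2) and the local bound $\nu_t=O(1/t)$. If $n=0$, it is (3). So as $T\to\infty$, the terms $x\ne0$ in the double integral contribute $\frac12\int_Y\Xi(n,v)\wedge c_1(\hw)$.

For $n\ne0$, the same estimates and $\Phi_t\to\delta_{w=0}$ give $c_n(Tv)\to\frac12\cG'(Z(n),1)$. For $n=0$, the vector $x=0$ contributes
$$
-\tfrac d4(-1)^d\vol(Y)\varphi(0)\log T=\kappa(v)-\kappa(Tv)
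$$
to \eqref{eq:flow}, and $c_0(Tv)-\kappa(Tv)\to0$ by Corollary \ref{cor:c0}.
\end{proof}

The same argument with $1$ in place of $\cG'$ shows that $\deg\hZ(n,v)=\deg Z(n)$ for $n\ne0$ and $d\ge2$.

\section{The proof of Theorem \ref{theo:constant}}\label{sect:constant}

\subsection{Some preparation}
We work on one component $Y_\fc$. Let $W=\Omega^\vee$ be the Lie algebra of the universal abelian scheme, let $W_j=\omega_j^{-1}$, and let $\Lambda=\fa z+\fb$ be the period lattice. In this section we scale the metric on $W$ so that $\Lambda$ has covolume one:
$$
\|w\|^2=\sum_j\rho_j|w_j|^2/y_j,\qquad d_F\,\N(\fa\fb)\prod_j\rho_j=1 .
$$
Let $\hw_0=(\omega,\|\cdot\|_0)$ be the dual of $\det\overline W$. Apply the construction of Section \ref{sect:Green} to the tautological section on the total space of $W$. Each $\lambda\in\Lambda$ is a holomorphic section of $W$ over $\HH^d$. With $r_j=\|\lambda_j\|^2$ one finds
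$$
\lambda^*\phi_{j,t}=\tfrac12(\pi tr_j-1)e^{-\pi tr_j}\mu_j .
$$
We obtain smooth forms on $Y_\fc$:
$$
\eta_t=\sum_{\lambda\ne0}\lambda^*\Xi_t,\qquad\vartheta_t=\sum_\lambda\lambda^*\Phi_t=dd^c\eta_t+c_d(\overline W).
$$

\begin{lemma}\label{lem:self}
Let $\mathcal S\to\tY$ be a morphism from a regular scheme of dimension $d$ which is projective and flat over $\Z$, and let $S=\mathcal S(\C)$. There is a constant $c$ such that, for $t=m^{-2}$ and integers $m\to\infty$,
\begin{equation}\label{eq:self}
\hdeg\big(\hc_d(\overline W)|\mathcal S\big)-\frac12\log(\pi e^\gamma t)\int_Sc_{d-1}(\overline W)+\frac12\int_S\eta_t=ct^{-d}+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal A\to\mathcal S$ be the abelian scheme, with zero section $e$, and let $o$ be the zero section of $W$. Put $\widehat e_t=(e,\exp_*\Xi_t)\in\widehat{\mathrm{CH}}{}^d(\mathcal A)_\Q$. We show that both sides of \eqref{eq:self} equal $\hdeg e^*\widehat e_t$.

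{\bf Step 1: passing from $\mathcal A$ to $W$.} Let $g$ be a Green current for $o$ on the compact K\"ahler manifold $\PP(W\oplus1)$, smooth away from $o$. Let $\varrho$ be a cut-off function which equals $1$ near $o$ and is supported where $\exp$ is injective. We claim that
\begin{equation}\label{eq:local}
\hdeg e^*(e,\exp_*(\varrho g))=\hdeg o^*(o,g).
\end{equation}

The difference of the two sides does not depend on $g$. Indeed, two choices of $g$ differ by a smooth form and a current $\partial\sigma_1+\bar\partial\sigma_2$. The smooth form changes both sides by the same amount. By Hodge theory and elliptic regularity, the $\sigma_i$ can be taken smooth away from $o$. Then $\varrho(\partial\sigma_1+\bar\partial\sigma_2)$ is, modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$, a smooth form vanishing near $o$, and it changes neither side.

Let $\mathcal B\to\mathcal S\times\PP^1$ be the deformation of $e$ to the normal cone. It is smooth, with fiber $\mathcal A$ at $0$ and fiber $W$ at $\infty$. It has a section $\tilde e$ with normal bundle $\widetilde W=W(-\infty)$. The exponential extends to an isomorphism between neighborhoods of the zero sections of $\widetilde W$ and $\mathcal B$, which is the identity at $\infty$.

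Choose a Green form $\tilde g$ on $\PP(\widetilde W\oplus1)$ with logarithmic singularity on the blow-up of the zero section \cite[1.3]{GS}. This property is preserved by $\exp$ and by restriction to $0$ and $\infty$. Consider the classes $\tilde e^*(\tilde e,\exp_*(\varrho\tilde g))$ and $o^*(o,\tilde g)$ on $\mathcal S\times\PP^1$. They have the same curvature, and both lift $c_d(\widetilde W)$. So they differ by $a(\sigma)$ with $dd^c\sigma=0$. The integral of $\sigma$ along $S$ is a harmonic function on $\PP^1$, hence constant. It vanishes at $\infty$, so it vanishes at $0$. This proves \eqref{eq:local}.

{\bf Step 2: the computation on $W$.} On the total space of $W$, give the pull-back of $W_j$ the smooth metric for which $-\log\|w_j\|^2$ is replaced by $\beta(tu_j)$. Number the $W_j$ so that the flag of (c) is cut out successively by $w_d,w_{d-1},\dots,w_1$. The product of the first arithmetic Chern classes of these bundles is then $(o,G_t)$, where
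$$
G_t=\sum_j\beta(tu_j)\,\phi_{1,t}\cdots\phi_{j-1,t}\,\delta_{w_{j+1}=\dots=w_d=0}.
$$
Restricting the metrics to $o$ gives
\begin{equation}\label{eq:star}
o^*(o,G_t)=\prod_j\big(\hc_1(\overline W_j)-a(\log(\pi e^\gamma t))\big).
\end{equation}

By their Gaussian decay, $G_t$ and $\Xi_t$ extend to Green currents on $\PP(W\oplus1)$ with the same curvature. So the pairing of $G_t-\Xi_t$ with a closed form $\sigma$ depends only on the cohomology class of $\sigma$. It is therefore unchanged if $\sigma$ is pulled back by $w\mapsto\epsilon w$. For degree reasons every term of $\sigma$ contains at least two fiber differentials, so the pairing is $O(\epsilon^2)$, and hence zero. By Hodge theory, $G_t-\Xi_t\in\operatorname{im}\partial+\operatorname{im}\bar\partial$.

The flag splits orthogonally over $\C$, so $\hc_d(\overline W)=\prod_j\hc_1(\overline W_j)$. The form $\exp_*((1-\varrho)\Xi_t)$ is smooth and restricts to $\eta_t$ along $e$. By \eqref{eq:local} and \eqref{eq:star}, $\hdeg e^*\widehat e_t$ is the left side of \eqref{eq:self}.

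{\bf Step 3: multiplication by $m$.} Let $\widehat e$ be $(-1)^d$ times the codimension $d$ part of the direct image to $\mathcal A$ of the arithmetic Chern character of the rigidified Poincar\'e bundle. By \cite[Theorem 1.1]{MR2}, $\widehat e$ is represented by the zero section with a Green current invariant under all $[m]_*$. The rigidification gives $e^*\widehat e=0$.

Write $\widehat e_1=\widehat e+a(\sigma)$ with $\sigma$ smooth. Since $[m]_*\Xi_1=\Xi_{m^{-2}}$, we have $\widehat e_t=[m]_*\widehat e_1$. Thus
$$
\hdeg e^*\widehat e_t=\frac12\int_{\mathcal A[m](\C)}\sigma .
$$
Locally on $S$, the family is a product with a real torus, in which the torsion sections are constant. The right side is then the sum of a smooth function on this torus over its $m$-torsion points. By Fourier expansion it is $cm^{2d}+o(1)$.
\end{proof}

Next we record an unfolding formula. The orbits of $\SL(\fa\oplus\fb)$ on $\Lambda-\{0\}$ correspond to the ideals $\fm\subset\OO$, through $\OO\lambda=\fm(F\lambda\cap\Lambda)$. For a given orbit, choose coordinates in which $\lambda=1$. Then $\fb=\fm^{-1}$ and $r_j=\rho_j/y_j$, and the stabilizer of $\lambda$ consists of the translations by $\fb\fa^{-1}$. After integrating over $\Re z$, the measure $\mu$ becomes
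\begin{equation}\label{eq:unfold}
(2\pi)^{-d}d_F^{3/2}\,(\N\fm)^{-2}\,dr_1\cdots dr_d .
\end{equation}
The canonical differential at the cusp $F\lambda$ is $\alpha=\pm(2\pi i)^d\,dw_1\cdots dw_d/(\sqrt{d_F}\,\N\fb)$, so
\begin{equation}\label{eq:alpha}
\|\alpha\|_0^2=(2\pi)^{2d}\,\N(\fa\fb^{-1})\,y_1\cdots y_d=\frac{(2\pi)^{2d}(\N\fm)^2}{d_F\,r_1\cdots r_d}.
\end{equation}
The dual lattice is $\Lambda^*=i\rho^{-1}(\mathfrak d\fa\fb)^{-1}\Lambda$, where $\mathfrak d$ is the different. It has covolume one and the same ratio $\fa\fb^{-1}$ at each cusp. So \eqref{eq:unfold} and \eqref{eq:alpha} also hold for vectors of $\Lambda^*$.

\begin{lemma}\label{lem:escape}
Let $f$ be as in {\rm(b)}, and put $\varepsilon=\int_{Y_\fc}c_d(\overline W)$. As $t\to0$,
$$
\int_{Y_\fc}\log\|f\|_0^2\,\vartheta_t=k\varepsilon\Big(2d\log2\pi-\log d_F-2\frac{\zeta_F'(2)}{\zeta_F(2)}-d\Big(1-\gamma+\log\frac t\pi\Big)\Big)+o(1).
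$$
\end{lemma}

\begin{proof}
Poisson summation gives
$$
\vartheta_t=c_d(\overline W)\sum_{0\ne\lambda\in\Lambda^*}\prod_j\frac{\pi r_j}{t^2}e^{-\pi r_j/t}.
$$
All terms have the same sign, so we may unfold. By \eqref{eq:unfold} and the formula for the volume, $\vartheta_t/\varepsilon$ becomes a probability measure. Under it, $\fm$ has weight $(\N\fm)^{-2}/\zeta_F(2)$, and the variables $\pi r_j/t$ are independent with density $ue^{-u}du$. The mean of $\log\N\fm$ is $-\zeta_F'(2)/\zeta_F(2)$, and the mean of $\log u$ is $1-\gamma$. By \eqref{eq:alpha}, the summand $k\log\|\alpha\|_0^2$ of $\log\|f\|_0^2$ gives the stated main term.

It remains to bound the contribution of $R(y)$, the mean of $\log|f/\alpha^k|^2$ over $\Re z$. Since $f$ has constant term $1$ and is invariant under squares of units, $|f/\alpha^k-1|<\frac12$ when $\|\alpha\|_0$ is large. There $R=0$. As $R$ is convex, $R\ge0$ everywhere. As $f$ has polynomial growth, $R=O(1+|\log\|\alpha\|_0|)$. By \eqref{eq:alpha}, $R$ is thus supported where $r_1\cdots r_d\gg1$, and it is $O(1+|\log r_1\cdots r_d|)$ there. Its mean tends to $0$ with $t$.
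\end{proof}

\subsection{Proof of Theorem \ref{theo:constant}}
By (a), (b) and (c), $\Div f$ is proper and horizontal in $\tY$. By de Jong's theorem \cite{dJ}, each of its components has a generically finite cover as in Lemma \ref{lem:self}. So \eqref{eq:self} holds with $\mathcal S=\Div f$.

Fix $t$. In a Siegel set, $\Lambda$ has $d$ successive minima of size $H^{-1/2d}$, and the others are bounded below. So $\eta_t$ and its invariant derivatives are $O(H^{1/2})$. Near the cusps, $\log\|f\|_0$ is $O(\log H)$ with bounded gradient, and the region $H\asymp T$ has volume $O(1/T)$. Hence the Poincar\'e--Lelong formula applies without boundary terms:
$$
\int_S\eta_t=\int_{Y_\fc}\log\|f\|_0^2\,\big(\vartheta_t-c_d(\overline W)\big)+k\int_{Y_\fc}\eta_t\wedge c_1(\hw_0),\qquad\int_Sc_{d-1}(\overline W)=-kd\varepsilon .
$$
By \eqref{eq:unfold}, $\int\eta_t\wedge c_1(\hw_0)$ is a constant times $t^{-d}$. So \eqref{eq:self} becomes
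$$
k\langle\hc_d(\overline W),\hw_0\rangle+\frac{kd\varepsilon}2\log(\pi e^\gamma t)+\frac12\int_{Y_\fc}\log\|f\|_0^2\,\vartheta_t=c't^{-d}+o(1).
$$
By Lemma \ref{lem:escape} the terms in $\log t$ cancel, and the left side converges. Hence $c'=0$, the limit is zero, and
$$
\langle\hc_d(\overline W),\hw_0\rangle=\varepsilon\Big(\frac{\zeta_F'(2)}{\zeta_F(2)}+\frac12\log d_F+\frac d2-d\gamma-d\log(2\pi^2)\Big).
$$
Passing to the metric \eqref{eq:metric} adds $a(\log\pi+C)$ to each $\hc_1(\overline\omega_j)$. This adds $d(\log\pi+C)$ inside the bracket. The theorem follows, since
$$
\frac{\xi'(2)}{\xi(2)}=\frac{\zeta_F'(2)}{\zeta_F(2)}+\frac12\log d_F-\frac d2(\gamma+\log\pi).
$$
\qed

\section{The proof of Theorem \ref{maintheo}}\label{sect:proof}

Since $\cG(\cdot,1)=1$, Theorem \ref{theo:lift} gives $\deg\widehat\phi(\tau)=I(\tau,1)=2\cE(\tau,1)$. It remains to prove that $\langle\hZ(n,v),\hw\rangle=c_n(v)$.

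{\bf Case 1: $d\ge2$ and $n\ne0$.} This follows from \eqref{eq:pair1}, Theorem \ref{theo:CM} and Proposition \ref{prop:Green}.

{\bf Case 2: $d\ge2$ and $n=0$.} We have
$$
(-2)^d\int_Yc_d(\overline\Omega)=(-1)^d\vol(Y),\qquad-\frac12\int_Y\prod_{j\ne i}(-\mu_j)\wedge c_1(\hw)=\frac{(-1)^d}4\vol(Y).
$$
By Theorem \ref{theo:constant}, the terms of \eqref{eq:Z0} other than $\Xi(0,v)$ therefore contribute exactly $\kappa(v)$. Now apply Proposition \ref{prop:Green}.

{\bf Case 3: $d=1$.} Here we argue as in \cite{BF} and \cite{DY}. We first check that $\hZ(n,v)$ has degree zero along the cusp. Up to $O(e^{-\epsilon y^2})$, only vectors with $c=0$ contribute to $\Xi(n,v)$ there. For $n\ne0$, their sum is a multiple of $y$ plus a smooth function vanishing at the cusp \cite[Lemma 5.3]{DY}.

For $n=0$, their sum is $\sum_{b\ne0}\varphi(b\ell)\beta(\pi b^2v/y^2)$. Its Mellin transform in $\sqrt v/y$ is $\frac2s\xi(s)P(1-s)$. The pole at $s=1$ gives a multiple of $y$, and the pole at $s=0$ gives
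$$
\varphi(0)(\log v-2\log y+\gamma-\log4\pi)+2P'(1).
$$
The remainder is $O(e^{-\epsilon y^2})$ by Poisson summation. In \eqref{eq:Z0}, the class $-2\varphi(0)\hw$ adds the local Green function $2\varphi(0)\log(4\pi e^{-C}y)$, and the last term adds $-\varphi(0)\log v-2P'(1)$. These cancel the displayed expression.

So for every $n$ the Green function is a multiple of $\log|e^{2\pi iz}|$ plus a smooth function vanishing at the cusp. As $e^{2\pi iz}$ is a local equation of the cusp over $\Z$, the degree along the cusp is zero. Using the section $\Delta$ of $\omega^{12}$, we get
$$
\langle\hZ(n,v),\hw\rangle=-\frac1{12}\int_Y\log\|\Delta\|\,\theta(n,v)\mu .
$$
This is $c_n(v)$ by the Kronecker limit formula and \eqref{eq:cn}.\qed

\begin{remark}\label{rem:DY}
Let $F=\Q$, let $N$ be square free, and let $L$ be the lattice of \cite{DY}. For a coset of $L$ in its dual, take for $\varphi$ the sum over $K/K_0(N)$ of the translates of its characteristic function. Then $P(s)=\prod_{p|N}(p+p^{1-s})$ for the zero coset, and $P=0$ otherwise. The corresponding component of the series of \cite{DY} has direct image $\widehat\phi(N\tau)$ on $\mathcal X_0(1)$. Comparing inducing sections shows that $2\cE(N\tau,s)$ is the same component of $\cE_L(\tau,s)/\prod_{p|N}(p^s-1)$. The factor $2$ appears because points have weight $2/|\mathrm{Aut}|$ in \cite{DY}. The derivative at $s=1$ is
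$$
\frac1{\prod_{p|N}(p-1)}\Big(\cE_L'(\tau,1)-\sum_{p|N}\frac p{p-1}\cE_L(\tau,1)\log p\Big),
$$
which is the right side of the height formula in \cite[Theorem 1.3]{DY}.
\end{remark}

\section{Modularity of the arithmetic theta function}\label{sect:modularity}

Let $\hw_\fc$ be equal to $\hw$ on $\cY_\fc$ and trivial on the other components. We first refine Theorem \ref{maintheo} to a single component.

\begin{proposition}\label{prop:component}
If $d\ge3$, then $\langle\widehat\phi(\tau),\hw_\fc\rangle=\cE'(\tau,1)/h^+$ for every $\fc$.
\end{proposition}

\begin{proof}
Let $\chi\ne1$ be a character of the narrow class group, viewed as a locally constant function on $Y$. We must show that $\sum_\fc\chi(\fc)\langle\hZ(n,v),\hw_\fc\rangle=0$. By Theorem \ref{theo:constant} and Proposition \ref{prop:Hecke}, it suffices to prove
$$
\sum_{A\in\CM(E)}\chi(A)=\sum_{A\in\CM(E)}\chi(A)h(A)=0,\qquad\mathcal J_n(v):=\int_Y\chi\,\theta_i(n,v)\,\mu=0 .
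$$
Tensoring $A$ with an ideal changes $\fc$ by a square, and preserves $\CM(E)$, the CM type and $\theta_i$. So we may assume $\chi^2=1$. Then $\chi$ is the function $\chi\circ\det$ on $[G]$.

On \eqref{eq:orbit}, the sum over $t$ vanishes unless $\chi$ is the character of $E/F$. In that case $\chi=\pm\epsilon_1\cdots\epsilon_d$ on \eqref{eq:orbit}, where $\epsilon_j$ is the sign of $\Im z_{\Sigma,j}$. By \cite[Th\'eor\`eme 0.3]{Co}, $h(\Sigma)$ is the value of a linear functional on the function $\sigma\mapsto|\Sigma\cap\sigma\Sigma|$ on $\mathrm{Gal}(\overline\Q/\Q)$. So it is a polynomial of degree at most $2$ in the $\epsilon_j$. Since $d\ge3$, both sums over $\Sigma$ vanish.

If $\chi$ is odd at some real place, then $\mathcal J_n=0$ because $\theta_i$ is $\mathbf K$-invariant. Assume that $\chi$ is totally even. If $-n$ is not a square, unfolding produces the integral of $\chi\circ\det$ over the torus of $F(\sqrt{-n})$. This vanishes unless $\chi$ is the character of that field, which forces $n\ll0$. So only $n\ll0$ and $n=0$ remain.

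Choose $j\ne i$. As $d\ge3$, Lemma \ref{lem:decay} applies to $\theta_{\{i,j\}}$. Then \eqref{eq:lower} shows that $\mathcal J_n(v)$ does not depend on $v_j$. As $v_j\to\infty$ it tends to $0$, by Lemma \ref{lem:decay}(1) if $n\ll0$, and by Lemma \ref{lem:decay}(3) and $\int_Y\chi\mu=0$ if $n=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:modularity}]
For $d\ge3$ one has $H^1(Y_\fc,\Q)=0$, and the classes of $\omega_1,\dots,\omega_d$ form a basis of $H^2(Y_\fc,\Q)$ \cite[III.6]{Fr}. So they form a basis of $\Pic(Y_\fc)_\Q$. The Galois group permutes them transitively. Hence a line bundle defined over $\Q$ is a rational multiple of $\omega$. This remains true on $\cY_\fc$, because its fibers are irreducible. It remains true on the compactification, which is normal with boundary of codimension $d$.

Thus $\widehat{\mathcal L}=\sum_\fc k_\fc\hw_\fc+a(u)$ up to torsion, with unique $k_\fc\in\Q$ and a unique smooth function $u$ on $Y$. The growth hypothesis means that $u=O(H^M)$ for some $M$. By Proposition \ref{prop:component},
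$$
\langle\widehat\phi(\tau),\widehat{\mathcal L}\rangle=\frac{\sum_\fc k_\fc}{h^+}\,\cE'(\tau,1)+\frac12I(\tau,u).
$$
Both terms are theta liftings, so they have the transformation law of $\Theta$.
\end{proof}

Finally, we show that the vertical components cannot be dropped.

\begin{proposition}
Let $F\ne\Q$, and let $\varphi$ be the characteristic function of $V(\A_f)\cap M_2(\widehat\OO)$. Form $\widehat\phi^{\,\flat}$ with the Zariski closure of $Z(n)$ in place of $\cZ(n)$. Then $\langle\widehat\phi^{\,\flat}(\tau),\hw\rangle$ is not modular of weight $3/2$ for any congruence subgroup.
\end{proposition}

\begin{proof}
Faltings' isogeny formula says that $h(A/D)=h(A)+\frac12\log|D|-\delta(D)$. Here $\delta(D)\ge0$ is the normalized logarithm of the order of the module of invariant differentials of the closure of $D$. It vanishes only if this closure is \'etale. By Proposition \ref{prop:Hecke}, the vertical part of $\cT_\fm A$ has height
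\begin{equation}\label{eq:defect}
\sum_D\big(\delta(D)-\log|D\cap D_0|\big)\ \in\ \sum_{p\mid\N\fm}\Q\log p .
\end{equation}

There are infinitely many odd $p$ with a prime $\fp\mid p$ such that $F_\fp\ne\Q_p$. Given one, choose $n\gg0$ in $\OO$, prime to $p$, such that $\fp=\mathfrak P\overline{\mathfrak P}$ splits in $E=F(\sqrt{-n})$. For $A\in\CM(E)$ we have $\delta(A[\mathfrak P])+\delta(A[\overline{\mathfrak P}])=\log\N\fp$. So for $\fm=\fp$, \eqref{eq:defect} is the sum of $\delta(D)$ over the other $\N\fp-1$ subgroups, and it is nonnegative.

Fix a $p$-adic place of $\overline\Q$. Since $F_\fp\ne\Q_p$, some CM type contains embeddings inducing both $\mathfrak P$ and $\overline{\mathfrak P}$. For this type, $A[\mathfrak P]$ and $A[\overline{\mathfrak P}]$ are not \'etale at that place. They have rank one over $\OO/\fp$, so they are connected, and then so is every $D$. Hence the vertical part of $\cT_\fp\CM(E)$ has positive height.

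Choose $\varpi\in\OO$ of valuation $1$ at $\fp$ and $0$ at the other primes above $p$. By the proof of Lemma \ref{lem:Hecke}, $Z(\varpi^2n)=(T_\fp-1)T'\CM(E)$, where $T'$ is a Hecke operator prime to $p$ of positive degree. By \eqref{eq:defect}, $\log p$ therefore occurs in the height of the vertical part of $\cZ(\varpi^2n)$. So the coefficients of the holomorphic series
$$
\cE'(\tau,1)-\langle\widehat\phi^{\,\flat}(\tau),\hw\rangle
$$
span an infinite dimensional $\Q$-vector space.

This is impossible for a holomorphic Hilbert modular form of weight $3/2$. Indeed, its product with the invertible integral series $\sum_{a\in\OO}q^{a^2}$ lies in a finite dimensional space of weight $2$ forms which has a basis with coefficients in a number field \cite{Sh}.
\end{proof}

\begin{thebibliography}{AGHM}

\bibitem[AGHM]{AGHM} F. Andreatta, E. Goren, B. Howard and K. Madapusi Pera, \emph{Faltings heights of abelian varieties with complex multiplication}, Ann. of Math. 187 (2018).

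\bibitem[As]{As} T. Asai, \emph{On a certain function analogous to $\log|\eta(z)|$}, Nagoya Math. J. 40 (1970).

\bibitem[Au]{Au} P. Autissier, \emph{Hauteur des correspondances de Hecke}, Bull. Soc. Math. France 131 (2003).

\bibitem[BGS]{BGS} J.-M. Bismut, H. Gillet and C. Soul\'e, \emph{Complex immersions and Arakelov geometry}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[BBK]{BBK} J. H. Bruinier, J. I. Burgos Gil and U. K\"uhn, \emph{Borcherds products and arithmetic intersection theory on Hilbert modular surfaces}, Duke Math. J. 139 (2007).

\bibitem[BF]{BF} J. H. Bruinier and J. Funke, \emph{Traces of CM values of modular functions}, J. Reine Angew. Math. 594 (2006).

\bibitem[Ch]{Ch} C.-L. Chai, \emph{Arithmetic minimal compactification of the Hilbert--Blumenthal moduli spaces}, Ann. of Math. 131 (1990).

\bibitem[Co]{Co} P. Colmez, \emph{P\'eriodes des vari\'et\'es ab\'eliennes \`a multiplication complexe}, Ann. of Math. 138 (1993).

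\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[DP]{DP} P. Deligne and G. Pappas, \emph{Singularit\'es des espaces de modules de Hilbert, en les caract\'eristiques divisant le discriminant}, Compositio Math. 90 (1994).

\bibitem[Di]{Di} F. Diamond, \emph{Compactifications of Iwahori-level Hilbert modular varieties}, J. Number Theory (2024).

\bibitem[Du]{Du} T. Du, \emph{Arithmetic theta products and doubling at arbitrary level}, arXiv:2611.08243.

\bibitem[DY]{DY} T. Du and T. Yang, \emph{Arithmetic Siegel--Weil formula on $X_0(N)$}, arXiv:1702.07917.

\bibitem[Fr]{Fr} E. Freitag, \emph{Hilbert modular forms}, Springer, 1990.

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GaS]{GaS} L. Garcia and S. Sankaran, \emph{Green forms and the arithmetic Siegel--Weil formula}, Invent. Math. 215 (2019).

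\bibitem[GS]{GS} H. Gillet and C. Soul\'e, \emph{Arithmetic intersection theory}, Publ. Math. IH\'ES 72 (1990).

\bibitem[Ho]{Ho} B. Howard, \emph{Intersection theory on Shimura surfaces}, Compos. Math. 145 (2009); II, Invent. Math. 183 (2011).

\bibitem[Ku1]{Ku1} S. Kudla, \emph{Central derivatives of Eisenstein series and height pairings}, Ann. of Math. 146 (1997).

\bibitem[Ku2]{Ku2} S. Kudla, \emph{Remarks on generating series for special cycles on orthogonal Shimura varieties}, Algebra Number Theory 15 (2021).

\bibitem[KM]{KM} S. Kudla and J. Millson, \emph{The theta correspondence and harmonic forms I}, Math. Ann. 274 (1986).

\bibitem[KRY]{KRY} S. Kudla, M. Rapoport and T. Yang, \emph{Derivatives of Eisenstein series and Faltings heights}, Compos. Math. 140 (2004).

\bibitem[K\"u]{Kuhn} U. K\"uhn, \emph{Generalized arithmetic intersection numbers}, J. Reine Angew. Math. 534 (2001).

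\bibitem[MR1]{MR1} V. Maillot and D. R\"ossler, \emph{Conjectures sur les d\'eriv\'ees logarithmiques des fonctions $L$ d'Artin aux entiers n\'egatifs}, Math. Res. Lett. 9 (2002).

\bibitem[MR2]{MR2} V. Maillot and D. R\"ossler, \emph{On a canonical class of Green currents for the unit sections of abelian schemes}, Doc. Math. 20 (2015).

\bibitem[PR]{PR} G. Pappas and M. Rapoport, \emph{Local models in the ramified case II. Splitting models}, Duke Math. J. 127 (2005).

\bibitem[RX]{RX} D. Reduzzi and L. Xiao, \emph{Partial Hasse invariants on splitting models of Hilbert modular varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem[Sh]{Sh} G. Shimura, \emph{The special values of the zeta functions associated with Hilbert modular forms}, Duke Math. J. 45 (1978).

\bibitem[Ya]{Ya} T. Yang, \emph{Faltings heights and the derivative of Zagier's Eisenstein series}, Heegner points and Rankin $L$-series, MSRI Publ. 49, 2004.

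\bibitem[Yu]{Yu} X. Yuan, \emph{Modular heights of quaternionic Shimura curves}, preprint, 2022.

\bibitem[YZ]{YZ} X. Yuan and S.-W. Zhang, \emph{On the averaged Colmez conjecture}, Ann. of Math. 187 (2018).

\bibitem[Zh]{Zh} B. Zhu, \emph{Arithmetic Siegel--Weil formula on $\mathcal X_0(N)$: singular terms}, arXiv:2401.06368.

\end{thebibliography}

\end{document}
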